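\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,times}
\usepackage[margin=2.5cm]{geometry}

\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hits}{hits}
\DeclareMathOperator{\diff}{diff}
\DeclareMathOperator{\lng}{long}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{property}{Property}

\title{Constant Factor Approximation for Partitioning Graphs\\ with Shuffled Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

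\begin{abstract}
We study graph partitioning when the only randomness in the input is the way one cluster is attached to the rest of the graph. Let $H$ be an arbitrary graph, $C$ a set of $s$ of its vertices, and $G$ an arbitrary graph on $C$. Permute the vertices of $C$ in $H$ at random and then add $G$. We show how to split the resulting graph into pieces of size at most $(1+\eps)s$ while cutting $O(m+s\polylog s)$ edges that touch $C$, where $m$ is the number of edges of $H$ that touch $C$. The bound does not depend on the size or structure of the rest of the graph.

For noise of polylogarithmic average degree, this gives constant factor approximations, with respect to the planted solution, for Small Set Expansion at every set size and for Multicut and Balanced $k$-Partitioning with any number of clusters. With permutation-invariant noise, such a guarantee was known for Balanced Cut with two equal clusters.

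The permutation need not be uniform. If it is $\kappa$-spread, the factors are $O(\log\kappa)$, and $O(\sqrt{\log\kappa})$ for Balanced Cut. The last bound interpolates between the constant factor of Makarychev, Makarychev and Vijayaraghavan and the worst-case factor of Arora, Rao and Vazirani.
\end{abstract}

\section{Introduction}\label{sec:intro}

The basic graph partitioning problems have polylogarithmic approximation algorithms. The standard factors are $O(\sqrt{\log n})$ for Balanced Cut~\cite{ARV}, $O(\log n)$ for Multicut~\cite{GVY}, and $O(\sqrt{\log n\log k})$ for Balanced $k$-Partitioning~\cite{KNS} and for Small Set Expansion with sets of size $n/k$~\cite{BFK}. Constant factors are not expected in the worst case~\cite{RS,RST}. A long line of work on planted and semi-random models~\cite{BCLS,FK,MMV12,MMV14} asks how little randomness is enough to make these problems easy.

Makarychev, Makarychev and Vijayaraghavan~\cite{MMV14} gave a very general answer for Balanced Cut. In their model with permutation-invariant edges (PIE), there are two clusters of size $n/2$, each carrying an arbitrary graph. The noise is another arbitrary graph $H$, whose vertices are permuted uniformly at random within each cluster. They find a balanced cut of cost $O(|E_H|+n\log^3n)$, and they suggest that other partitioning problems should be tractable as well.

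Their theorem leaves three questions. Can one find a cluster that is a tiny part of the graph? Does the rest of the graph have to be random? And what happens if the noise is correlated with the structure of the cluster? We answer all three with one algorithm. It suffices that the cluster itself is randomly attached, whatever its size, and the price of correlation is logarithmic.

We measure correlation by the vertex-spread condition of Pham, Sah, Sawhney and Simkin~\cite{PSSS}.

\begin{definition}
Let $C\subset V$ and $\kappa\ge 2$. A random permutation $\pi$ of $V$ with $\pi(C)=C$ is \emph{$\kappa$-spread on $C$} if, for every $j$, all distinct $x_1,\dots,x_j\in C$ and all $v_1,\dots,v_j\in C$,
$$\Pr\big(\pi(x_1)=v_1,\dots,\pi(x_j)=v_j\big)\le (\kappa/|C|)^j.$$
\end{definition}

A uniform permutation of $C$ is $e$-spread, since $c!/(c-j)!\ge (c!)^{j/c}\ge (c/e)^j$. At the other extreme, every permutation, even a deterministic one, is $|C|$-spread.

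\begin{definition}[Shuffled Cluster Model]\label{def:model}
An adversary chooses a set $V$ of $n$ vertices, a subset $C$, a graph $G$ on $C$, and a graph $H$ on $V$. A random permutation $\pi$ is $\kappa$-spread on $C$ and fixes all other vertices. The input is $F=G\cup\pi H$. We call $C$ a \emph{$\kappa$-shuffled cluster} of $F$. An edge \emph{touches} $C$ if it has an endpoint in $C$, and $m$ denotes the number of edges of $H$ that touch $C$.
\end{definition}

If $H$ has no edges inside $C$, then $m$ is exactly the size of the edge boundary $\partial C$. Edges of $H$ that do not touch $C$ are not counted in $m$, and they may form a worst-case instance of any size.

To cover Multicut, we also allow a set $D$ of \emph{forbidden pairs} of vertices, fixed before $\pi$ is drawn. Our main result is the following.

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1]$. There is a randomized polynomial-time algorithm that, given $F$, $D$, $s\geq 1$ and $\kappa$, partitions $V$ into pieces of size at most $(1+\eps)s$, none of which contains a forbidden pair. Suppose that $C$ is a $\kappa$-shuffled cluster that contains no forbidden pair, and $s/2\le |C|\le s$. Then, with probability at least $1-s^{-2}$ over $\pi$, the expected number of cut edges that touch $C$ is
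$$O(m\log\kappa+s\log^6 s).$$
\end{theorem}

The algorithm does not know $C$, $G$, $H$ or the distribution of $\pi$. Note that $n$ does not appear in the bound. We first apply the theorem to a single cluster.

\begin{corollary}[Small Set Expansion]\label{cor:sse}
Fix $\eps\in(0,1/3]$. Let $C$ be a $\kappa$-shuffled cluster of size $s\ge2$, and let $B=m\log\kappa+s\log^6s$. Given $F$, $s$ and $\kappa$, the following can be done in polynomial time, with probability at least $1-2s^{-2}$.

I. Find a set $S$ with $s/2\le|S|\le(1+\eps)s$ and $|\partial S|=O(B)$.

II. Find a list of sets, one of which differs from $C$ in at most $3\eps s$ vertices, provided that every $A\subset C$ with $|A|\le s/2$ has at least $K_\eps B|A|/s$ boundary edges in $G$. Here $K_\eps$ is a constant.
\end{corollary}

So a cluster can be recovered once its inner expansion exceeds $B/s$ by a constant factor. Next, suppose that the whole graph consists of clusters.

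\begin{theorem}[Many Clusters]\label{thm:many}
Fix $\eps\in(0,1]$. Let $C_1,\dots,C_k$ be a partition of $V$ into sets of size at most $s$ that contain no forbidden pair. Let $G$ be any graph with no edges between different $C_i$, and let $H$ be any graph on $V$. Let $F=G\cup\pi H$, where $\pi$ acts on the sets $C_i$ by independent $\kappa$-spread permutations. Given $F$, $D$, $s$ and $\kappa$, a polynomial-time algorithm partitions $V$ into pieces of size at most $(1+\eps)s$ with no forbidden pair. With probability $1-o(1)$, it cuts
$$O(|E_H|\log\kappa+n\log^6n)$$
edges. The constant does not depend on $k$ or on the sizes of the clusters.
\end{theorem}

With $s=n$, this is an algorithm for Multicut. With $s=n/k$ and $D=\varnothing$, it is a bicriteria algorithm for Balanced $k$-Partitioning: merging pairs of pieces of size at most $n/k$ for as long as possible leaves at most $k$ pieces, each of size at most $2n/k$. The case $\kappa=e$ covers every noise distribution that is invariant under permutations within the clusters, since we may condition on the noise and then permute it uniformly.

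For Balanced Cut, we get a better dependence on $\kappa$.

\begin{theorem}[Balanced Cut]\label{thm:balanced}
Let $C$ be a $\kappa$-shuffled cluster of size $n/2$. Given $F$ and $\kappa$, a polynomial-time algorithm finds, with probability $1-o(1)$, a cut with $\Omega(n)$ vertices on each side and cost
$$O(m\sqrt{\log\kappa}+n\log^3n).$$
\end{theorem}

For $\kappa=e$, this is the bound of~\cite{MMV14}, with only one side of the cut permuted. For $\kappa=n/2$, every bisection of every graph satisfies the hypothesis, and we get the factor of~\cite{ARV} up to the additive term.

\textbf{Remark:} As in~\cite{MMV14}, graphs are unweighted, the benchmark is the planted solution and not the optimum, and there is an additive term. Theorem~\ref{thm:main} gives a constant factor with respect to $|\partial C|$ when $\kappa=O(1)$ and $|\partial C|=\Omega(m+s\log^6s)$. We have not optimized the exponent $6$. Our algorithms are randomized, while that of~\cite{MMV14} is deterministic.

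\subsection{Comparison with other models}

\begin{table}[t]
\centering\small
\begin{tabular}{|p{2.2cm}|p{4.3cm}|p{4.6cm}|p{3.4cm}|}
\hline
\textbf{model} & \textbf{what is random} & \textbf{constant factor for} & \textbf{noise edges needed}\\
\hline
semi-random \cite{MMV12} & each crossing pair, independently and with the same probability & Balanced Cut, Sparsest Cut, Small Set Expansion, Multicut, Min Uncut & $n\polylog n$, even for a small set\\
\hline
PIE \cite{MMV14} & uniform permutations of two clusters of size $n/2$ & Balanced Cut & $n\log^3n$\\
\hline
this paper & an $O(1)$-spread permutation of each cluster to be found & Balanced Cut, Small Set Expansion, Multicut, Balanced $k$-Partitioning, Min Uncut & $s\polylog s$ for one cluster of size $s$; $n\polylog n$ for a partition\\
\hline
\end{tabular}
\caption{Models in which the graphs inside the clusters are arbitrary. Guarantees for problems with size constraints are bicriteria in all three models.}
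\label{table:compare}
\end{table}

The closest results are those of~\cite{MMV12,MMV14}; see Table~\ref{table:compare}. The Small Set Expansion algorithm of~\cite{MMV12} needs so much noise that a typical vertex \emph{outside} the planted set has polylogarithmically many neighbors in it. Corollary~\ref{cor:sse} needs polylogarithmically many boundary edges per vertex \emph{inside} the set, and their other endpoints may be chosen adversarially. On the other hand, the adversary of~\cite{MMV12} builds the rest of the graph after seeing the noise, so neither model contains the other. Cohen-Addad, d'Orsi and Mousavifar~\cite{CdM} gave an almost linear time algorithm for Balanced Cut in that model.

Other planted models allow arbitrary crossing edges but require clusters to be spectral expanders~\cite{MMV12,LV}. For $k$ such clusters, Louis and Venkat~\cite{LV} obtain a bicriteria factor $O(k)$. In the worst case, factors polylogarithmic in the size of the optimal cut are known~\cite{ALLS}. Random planting in an adversarial host graph was studied for coloring by David and Feige~\cite{DF}.

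\subsection{Motivation}

Think of $C$ as one workplace in a large social network. The graph $G$ records who works with whom, and $H$ records all other ties. It is plausible that a person's position in $G$ says little about his or her ties in $H$. It is much less plausible that it says nothing: senior employees, for example, may be well connected in both graphs. A uniform permutation rules this out.

Spread permutations allow it. Suppose that the members of $C$ have hidden types, each type makes up at least a $1/q$ fraction of $C$, and $\pi$ is uniform within each type. Then $\pi$ is $eq$-spread, and both graphs may depend on the types in any way. Our factor $O(\log q)$ is proportional to the number of bits needed to name a type. No assumption is made about other communities in the network.

\subsection{Model with an Adaptive Adversary}\label{sec:adaptive}

If the additive term may depend on $n$, the adversary can be given more power. In the \emph{adaptive model}, $C$, $G$, $H$ and $m$ are as in Definition~\ref{def:model}. The permutation $\pi$ is $\kappa$-spread on $C$, but may also move other vertices. After seeing $\pi$, the adversary picks any graph $F\supset G$ in which every edge touching $C$ belongs to $G\cup\pi H$.

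\begin{theorem}\label{thm:adaptive}
In the adaptive model, Theorem~\ref{thm:main} holds with the bound $O(m\log\kappa+n\log^3s)$, and Theorem~\ref{thm:balanced} holds as stated.
\end{theorem}

\begin{corollary}[Min Uncut and Unique Games]\label{cor:ug}
Take a satisfiable unique game with alphabet size $q$ on a graph $G$ with vertex set $V$, any graph $H$ on $V$, and a permutation $\pi$ that is $\kappa$-spread on $V$. After seeing $\pi$, an adversary adds one arbitrary permutation constraint for each edge of $\pi H$. Then, with probability $1-o(1)$, a polynomial-time algorithm finds an assignment that violates $O(q\,|E_H|\log\kappa+qn\log^3n)$ constraints.
\end{corollary}

Min Uncut is a special case with $q=2$.

\subsection{Techniques}

This overview is informal. The algorithm repeatedly solves an SDP, cuts the edges that are long in the solution, and removes balls that contain at least about $\beta s$ vertices. The threshold $\beta$ is squared after each iteration. An iteration cuts $O(\log(1/\beta))$ edges of $G$ for each unit of SDP cost on $G$, so we need this cost to fall polynomially in $\beta$.

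Call a vertex of $C$ \emph{conflicted} if it has many short edges in both $G$ and $\pi H$. The SDP cost on $G$ in the next iteration is controlled by the conflicted vertices. The position of a conflicted vertex can be estimated in two ways: from a sparse sample of its neighbors in $G$, and from a sparse sample of its neighbors in $H$. If no ball is crowded, agreement of the two estimates is an event of probability about $\kappa\beta$. We would like to take a union bound over the positions of the sampled vertices.

For a small cluster, this union bound fails. The $m$ boundary edges may end in $m$ different vertices. If the rest of the graph falls apart into tiny groups in the SDP solution, each of these endpoints can follow its neighbor in $C$ at no cost. Then all boundary edges are short, however random $\pi$ is.

We remove this freedom by adding a von Neumann entropy term to the first SDP. The term costs only $s\polylog s$ on $C$. Because it is strongly convex, all but about $m/\polylog s$ vertices outside $C$ stay close to where they would be if $C$ were deleted from the graph. Those positions do not depend on $\pi$, so the union bound need not range over them. After the first iteration, almost all surviving boundary edges end in a set of $s\polylog s$ vertices. The later iterations depend on $\pi$ in a complicated way, but a set of this size is small enough for the union bound.

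\paragraph{Technical Comparison}
The alternation of long edge removal and heavy ball removal comes from~\cite{MMV12,MMV14}. The use of an SDP whose cost is controlled only on the planted set comes from~\cite{KMM,MMV12}. Locating a vertex by sampled neighbors in both graphs is the central idea of the Kolmogorov complexity argument in~\cite{MMV14}. Our structural theorem turns that idea into an exponential moment bound, which applies to spread permutations and does not involve $n$. We need neither the budgets nor the Damage Control procedure of~\cite{MMV14}.

That strong convexity implies stability is a standard principle~\cite{BE}. It has been applied to SDPs for private community detection~\cite{CCd}, and the von Neumann entropy underlies the matrix multiplicative weights method~\cite{AK}. The main new step here is to use it to make the surroundings of a cluster nearly independent of the shuffle.

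\section{Preliminaries}\label{sec:prelim}

Graphs are simple, and we identify a graph with its edge set. We write $\log$ for $\log_2$. Hidden constants may depend on $\eps$ only. If $s<2$, the partition into singletons proves Theorem~\ref{thm:main}, so let $s\ge2$. Every permutation is $s$-spread on $C$, so we may assume $2\le\kappa\le s$.

For a positive semidefinite matrix $X$, let $\Ent(X)=\Tr(X\ln X)$, with $0\ln0=0$. The following facts are standard; Appendix~\ref{app:entropy} has a proof.

\begin{lemma}\label{lem:entropy}
Let $X$ and $Y$ be positive semidefinite $k\times k$ matrices with unit diagonal.

I. $0\le \Ent(X)\le k\ln k$.

II. $\Ent(X)+\Ent(Y)-2\Ent\big(\frac{X+Y}{2}\big)\ge\frac12\|\sqrt X-\sqrt Y\|_{\mathrm F}^2$, where $\|\cdot\|_{\mathrm F}$ is the Frobenius norm.

III. If $X_1$ and $X_2$ are complementary principal submatrices of $X$, then $\Ent(X)\ge\Ent(X_1)+\Ent(X_2)$.
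\end{lemma}

\begin{figure}[t]
\hrule\medskip
\begin{align}
&\text{minimize}\quad \Phi(X)=\sum_{(u,v)\in F'}(1-X_{uv})+T\cdot\Ent(X)\notag\\
\intertext{over positive semidefinite matrices $X$ indexed by $V'$ such that, for all $u,v,w\in V'$,}
&X_{uu}=1,\qquad X_{uv}\ge0,\qquad X_{uv}=0\ \text{ if }(u,v)\in D,\label{sdp:basic}\\
&\textstyle\sum_{v'\in V'}X_{uv'}\le s,\label{sdp:spread}\\
&X_{uv}+X_{vw}\le1+X_{uw}.\label{sdp:triangle}
\end{align}
\hrule
\caption{The regularized SDP for a graph $F'$ on $V'\subset V$, with parameter $T\ge0$.}
\label{fig:sdp}
\end{figure}

We use the convex program in Figure~\ref{fig:sdp}. Setting all free off-diagonal entries to $1/(10n)$ gives an interior point, and the ellipsoid method finds in polynomial time a feasible solution within $1$ of the optimum. This is what we mean by solving the SDP. The following matrices are feasible on their index sets: a principal submatrix of a feasible matrix, a block-diagonal matrix with feasible blocks, and the all-ones matrix on a subset of $C$.

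Write $X_{uv}=\langle\varphi(u),\varphi(v)\rangle$ with unit vectors $\varphi(u)\in\bbR^n$. By~(\ref{sdp:triangle}), $d(u,v)=1-X_{uv}$ satisfies the triangle inequality. Let $\Ball(u,\tau)=\{v\in V':d(u,v)\le\tau\}$. By (\ref{sdp:basic}) and~(\ref{sdp:spread}),
\begin{equation}\label{eq:ball}
|\Ball(u,\tau)|\le s/(1-\tau)\qquad\text{for }\tau<1.
\end{equation}
We also use the angle $\angle(u,v)$ between $\varphi(u)$ and $\varphi(v)$. Set $\rho=\eps/10$ and $r=\sqrt{\rho/200}$, so that $21r<1/2$. An edge $(u,v)$ is \emph{short} if $\angle(u,v)\le r$, and \emph{long} otherwise. Since $\theta^2/3\le1-\cos\theta\le\theta^2/2$ on $[0,1]$,
\begin{equation}\label{eq:angles}
\angle(u,v)\le20r\ \Longrightarrow\ d(u,v)\le\rho,\qquad\qquad \angle(u,v)>r\ \Longrightarrow\ d(u,v)\ge\rho/600.
\end{equation}

\section{Algorithm}\label{sec:algo}

The algorithm is shown in Figure~\ref{fig:algo}. It maintains a set $V_t$ of \emph{active} vertices and the graph $F_t$ of uncut edges between them. In the last iteration $\beta_ts/2<1$, so every active vertex is heavy and is placed in a piece. All thresholds $\beta_t$ that are used lie in $[s^{-10},\kappa^{-10}]$.

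\begin{figure}[t]
\hrule\medskip
\noindent\textbf{Main Algorithm}

\smallskip
\noindent\textbf{Input:} a graph $F$, forbidden pairs $D$, numbers $s$ and $\kappa$.
\begin{itemize}
\item Let $F_0=F$, $V_0=V$, $\beta_0=\kappa^{-10}$ and $\beta_{t+1}=\beta_t^2$.
\item Let $T_0=\log^3s$ and $T_t=0$ for $t\ge1$. In the adaptive model, let $T_0=0$ as well.
\item For $t=0,1,\dots$, up to and including the first $t$ with $\beta_ts/2<1$:
\begin{enumerate}
\item Solve the SDP for $F_t$ with $T=T_t$. Denote the vectors by $\varphi_t$ and the distances by $d_t$.
\item \textbf{Long Edges Removal.} Cut all long edges.
\item Call $u\in V_t$ \emph{heavy} if $|\Ball(u,\rho)|>\beta_ts/2$. Choose a maximal set $N$ of heavy vertices with pairwise distances greater than $2\rho$.
\item \textbf{Heavy Vertices Removal.} Pick $\tau\in[2\rho,3\rho]$ and an order of $N$ uniformly at random. For each $c\in N$ in this order, form a piece from the vertices of $\Ball(c,\tau)$ that are still active, make them inactive, and cut the edges leaving the piece.
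\item Let $F_{t+1}$ be the remaining graph on the set $V_{t+1}$ of active vertices.
\end{enumerate}
\item \textbf{Return} all pieces.
\end{itemize}
\hrule
\caption{The partitioning algorithm.}
\label{fig:algo}
\end{figure}

\subsection{Analysis}\label{sec:analysis}

Let $G_t=F_t\cap G$ and $H_t=F_t\cap\pi H$; an edge may lie in both. Let $R_t$ be the number of edges of $G$ cut before iteration $t$, and let
$$\cost_t=\sum_{e\in G_t}d_t(e).$$
The analysis has two parts. The first is a rounding lemma, which holds for every input.

\begin{lemma}\label{lem:round}
Every piece has size at most $(1+\eps)s$ and contains no forbidden pair. No heavy vertex stays active. Given the history up to Step 1 of iteration $t$, each edge $e\in F_t$ is cut in this iteration with probability $O(\log(1/\beta_t))\,d_t(e)$.
\end{lemma}

The second part bounds the SDP cost. It holds for all \emph{good} permutations, which we define in Section~\ref{sec:property}. A permutation is good with probability at least $1-s^{-2}$.

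\begin{theorem}\label{thm:cost}
If $\pi$ is good, then for all random choices of the algorithm, $\cost_0=O(m+s\log^4s)$ and
$$\cost_t\le 2K\beta_{t-1}^{1/3}(m+R_t)+a\qquad\text{for }t\ge1,$$
where $K$ is an absolute constant and $a=O(m/\log s+s\log^5s)$. In the adaptive model, $\cost_0\le m+1$, and the displayed bound holds with $a=O(r^{-2}n\log^2s)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of its adaptive version]
Fix a good $\pi$. Let $L_t=\log(1/\beta_t)=10\cdot2^t\log\kappa$ and $y_t=m+\Exp R_t$. By Lemma~\ref{lem:round} and Theorem~\ref{thm:cost}, $y_1=m+O(\log\kappa)\cost_0$, and for $t\ge1$,
\begin{equation}\label{eq:recurrence}
y_{t+1}\le\big(1+O(L_t\beta_{t-1}^{1/3})\big)\,y_t+O(L_ta).
\end{equation}
The numbers $L_t$ double and are at most $10\log s$. Hence $\sum_tL_t=O(\log s)$ and $\sum_tL_t\beta_{t-1}^{1/3}=\sum_tL_t2^{-L_t/6}=O(1)$. So the final value of $y_t$ is $O(y_1+a\log s)$. This is $O(m\log\kappa+s\log^6s)$, or $O(m\log\kappa+n\log^3s)$ in the adaptive model. Apart from edges of $G$, at most $m$ edges of $F$ touch $C$, and the bound follows.
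\end{proof}

\subsection{Structural Property --- Definition}\label{sec:property}

An \emph{embedding} is any map from $V$ to the unit sphere of $\bbR^n$; it need not satisfy the SDP constraints. For an embedding $\varphi$, let $\lng(\varphi)$ be the number of long edges of $G$. A vertex $u\in C$ is \emph{$\beta$-light} if at most $\beta|C|$ vertices of $C$ lie within angle $20r$ of it.

Suppose that we are also given a \emph{reference} embedding $\psi$ and a set $Q\subset V$. Call a vertex $w$ \emph{covered} if $w\in Q$ or the angle between $\varphi(w)$ and $\psi(w)$ is at most $r$. For $u\in C$, let
\begin{align*}
g(u)&=\text{the number of short edges of $G$ at $u$},\\
h(u)&=\text{the number of short edges of $\pi H$ from $u$ to covered vertices}.
\end{align*}

\begin{property}[with parameters $\psi$, $r$, $\beta$]\label{prop:main}
For every embedding $\varphi$ and every set $Q\supset C$ such that $\pi$ fixes all vertices outside $Q$,
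$$\sum_{u\in C\text{ is $\beta$-light}}\min\{g(u),h(u)\}\le K\Big(\beta^{1/3}\big(m+\lng(\varphi)\big)+r^{-2}|Q|\log^2s\Big).$$
\end{property}

Theorem~\ref{thm:structural} shows that for fixed parameters with $s^{-10}\le\beta\le\kappa^{-10}$, the property holds with probability at least $1-s^{-4}$.

We choose the reference as follows. Let $Y$ be an exact minimizer of the SDP for the graph $H[V\setminus C]$ with $T=T_0$. For $w\notin C$, let $\psi(w)$ be row $w$ of $\sqrt Y$, padded with zeros. It is a unit vector since $Y_{ww}=1$. On $C$, define $\psi$ arbitrarily. This embedding does not depend on $\pi$. In the adaptive model, any fixed $\psi$ will do.

Let $\beta_*=\min\{\beta_0,\log^{-3}s\}$. We call $\pi$ \emph{good} if Property~\ref{prop:main} holds for $\beta=\beta_*$ and for every $\beta_t$ used by the algorithm. There are at most $2+\log s\le s^2$ such values, so $\pi$ is good with probability at least $1-s^{-2}$.

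\subsection{Long Edges and Heavy Vertices Removal}

Step 4 is the random partition of Calinescu, Karloff and Rabani~\cite{CKR}, applied to the set $N$.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
A piece lies in a ball of radius $3\rho$. By~(\ref{eq:ball}), its size is at most $s/(1-3\rho)\le(1+\eps)s$. Its diameter is at most $6\rho<1$, while forbidden pairs are at distance $1$. By the maximality of $N$, every heavy vertex is within $2\rho$ of $N$, so it is removed.

A long edge has $d_t(e)\ge\rho/600$, so the bound on the probability is trivial for it. Let $e=(u,v)$ be short; then $d_t(e)\le\rho$. A center $c\in N$ can capture $u$ or $v$ only if $d_t(c,u)\le4\rho$. The balls of radius $\rho$ around such centers are disjoint, contain more than $\beta_ts/2$ vertices each, and lie in $\Ball(u,5\rho)$, which has at most $2s$ vertices. So there are at most $4/\beta_t$ such centers.

Sort these centers by their distance to $\{u,v\}$. If $e$ is cut, then the first ball that meets $\{u,v\}$ contains exactly one of the two vertices. For this to be the ball of the $i$-th center, $\tau$ must fall in an interval of length at most $d_t(e)$, and this center must precede the $i-1$ closer ones in the random order. The probability that both happen is at most $d_t(e)/(\rho i)$. Summing over $i\le4/\beta_t$ completes the proof.
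\end{proof}

\section{Bounding the Cost of the SDP}\label{sec:cost}

\subsection{Locality and Stability}

The total cost of the SDP may be far larger than $m$. The next lemma says that the cost inside a subset of $C$ is controlled by the boundary of that subset. It also says that the subset has little influence on the solution elsewhere.

\begin{lemma}\label{lem:local}
Let $X$ be a solution of the SDP for a graph $F'$ on $V'$, within $1$ of the optimum. Let $A\subset C\cap V'$ and $\bar A=V'\setminus A$. Let $Y$ be an optimal solution for $F'[\bar A]$ with the same $T$. Then
$$\sum_{e\in F'[A]}d(e)+\frac T2\,\big\|\sqrt{X_{\bar A}}-\sqrt Y\big\|_{\mathrm F}^2\le|\partial_{F'}A|+Ts\ln s+1,$$
where $X_{\bar A}$ is the principal submatrix of $X$ on $\bar A$.
\end{lemma}

\begin{proof}
Let $\bar\Phi$ be the objective for $F'[\bar A]$. The block-diagonal matrix with the all-ones block on $A$ and the block $Y$ on $\bar A$ is feasible. Therefore,
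$$\Phi(X)\le\bar\Phi(Y)+|\partial_{F'}A|+Ts\ln s+1.$$
By parts I and III of Lemma~\ref{lem:entropy},
$$\Phi(X)\ge\sum_{e\in F'[A]}d(e)+\bar\Phi(X_{\bar A}).$$
The midpoint $Z=(X_{\bar A}+Y)/2$ is feasible, so $\bar\Phi(Z)\ge\bar\Phi(Y)$. The edge term of $\bar\Phi$ is affine, and part II gives
$$\bar\Phi(X_{\bar A})-\bar\Phi(Y)\ge\bar\Phi(X_{\bar A})+\bar\Phi(Y)-2\bar\Phi(Z)\ge\frac T2\,\big\|\sqrt{X_{\bar A}}-\sqrt Y\big\|_{\mathrm F}^2.$$
The three inequalities together prove the lemma.
\end{proof}

For $t\ge1$, we measure progress by
$$M_t=\sum_{u\in C\cap V_t}\min\{\deg(u,G_t),\deg(u,H_t)\}.$$

\begin{lemma}\label{lem:potential}
For $t\ge1$, $\cost_t\le2M_t+1$.
\end{lemma}

\begin{proof}
Let $A=\{u\in C\cap V_t:\deg(u,G_t)>\deg(u,H_t)\}$ and $A'=(C\cap V_t)\setminus A$. Then
$$M_t=\sum_{u\in A}\deg(u,H_t)+\sum_{u\in A'}\deg(u,G_t).$$
An edge of $F_t$ that leaves $A$ either lies in $H_t$, or lies in $G_t$ and ends in $A'$. Hence $|\partial_{F_t}A|\le M_t$. By Lemma~\ref{lem:local} with $T=0$, the edges inside $A$ have total length at most $M_t+1$. Every other edge of $G_t$ touches $A'$. There are at most $M_t$ such edges, and each has length at most $1$.
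\end{proof}

\subsection{The First Iteration}

In this subsection we work in the model of Definition~\ref{def:model}. This is the only place where the entropy term is needed.

\begin{lemma}\label{lem:first}
If $\pi$ is good, then $\cost_0=O(m+s\log^4s)$, and there is a set $Q_1\supset C$ of size $O(s\log^3s)$ such that
\begin{equation}\label{eq:outside}
\sum_{u\in C\cap V_1}\min\{\deg(u,G_1),h^{\mathrm{out}}(u)\}=O(m/\log s+s\log^3s).
\end{equation}
Here $h^{\mathrm{out}}(u)$ is the number of edges of $H_1$ from $u$ to $V\setminus Q_1$.
\end{lemma}

\begin{proof}
Let $X$ be the first SDP solution, and let $W=m+T_0s\ln s+1=O(m+s\log^4s)$. Apply Lemma~\ref{lem:local} with $A=C$. Since $\pi$ fixes the vertices outside $C$, we have $F[V\setminus C]=H[V\setminus C]$, so we can use the matrix $Y$ that defines $\psi$. We get
$$\cost_0\le W\qquad\text{and}\qquad\big\|\sqrt{X_{V\setminus C}}-\sqrt Y\big\|_{\mathrm F}^2\le2W/T_0.$$
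By~(\ref{eq:angles}), $\lng(\varphi_0)=O(W)$.

The vectors $\varphi_0(w)$, $w\notin C$, have the same Gram matrix as the rows of $\sqrt{X_{V\setminus C}}$. After an orthogonal transformation of all the vectors $\varphi_0$, we may assume that they equal these rows, padded with zeros. Then $\sum_{w\notin C}\|\varphi_0(w)-\psi(w)\|^2\le2W/T_0$. Let $Q_0$ consist of $C$ and all $w$ for which the angle between $\varphi_0(w)$ and $\psi(w)$ exceeds $r$. Then
$$|Q_0|\le s+O(W/\log^3s),$$
and every vertex is covered with respect to $Q_0$.

Let $Q_1$ consist of $C$ and all $F_1$-neighbors of those vertices of $C\cap V_1$ that are not $\beta_*$-light in $\varphi_0$. We bound its size. Vertices of $V_1$ were not heavy in iteration $0$. By~(\ref{eq:angles}) and $s/2\le|C|$, every vertex of $C\cap V_1$ is therefore $\beta_0$-light. So $Q_1=C$ if $\beta_*=\beta_0$. Otherwise $\beta_*=\log^{-3}s$. Each $w\in Q_1\setminus C$ is within angle $21r$ of more than $\beta_*|C|$ vertices of $C$, and hence $\sum_{v\in C}X_{vw}\ge\beta_*|C|/2$. By~(\ref{sdp:spread}), $\sum_{v\in C}\sum_wX_{vw}\le s|C|$. Thus $|Q_1\setminus C|\le2s\log^3s$.

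If $h^{\mathrm{out}}(u)>0$, then $u$ is $\beta_*$-light in $\varphi_0$, by the definition of $Q_1$. All edges of $F_1$ are short in $\varphi_0$. So Property~\ref{prop:main}, applied to $\varphi_0$, $Q_0$ and $\beta_*$, bounds the sum in~(\ref{eq:outside}) by
$$O\big(\beta_*^{1/3}W+|Q_0|\log^2s\big)=O\big(W/\log s+s\log^2s\big)=O\big(m/\log s+s\log^3s\big).$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cost}}

\begin{proof}
In the model of Definition~\ref{def:model}, Lemma~\ref{lem:first} bounds $\cost_0$ and provides the set $Q_1$. In the adaptive model, Lemma~\ref{lem:local} with $A=C$ and $T=0$ gives $\cost_0\le m+1$. There we take $Q_1=V$, so that the sum in~(\ref{eq:outside}) is zero.

Let $t\ge1$. Extend $\varphi_{t-1}$ to $V$ by sending all vertices outside $V_{t-1}$ to one common unit vector, orthogonal to the vectors of $V_{t-1}$. A long edge of $G$ in this embedding has an endpoint in $V_{t-1}$. It was cut either before iteration $t-1$ or at Step 2 of that iteration. Hence $\lng(\varphi_{t-1})\le R_t$.

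Every edge of $F_t$ is short in $\varphi_{t-1}$. No vertex of $C\cap V_t$ was heavy in iteration $t-1$, so by~(\ref{eq:angles}) all of them are $\beta_{t-1}$-light. Let $h^{\mathrm{in}}(u)$ be the number of edges of $H_t$ from $u$ to $Q_1$. Since $F_t\subset F_1$,
$$\min\{\deg(u,G_t),\deg(u,H_t)\}\le\min\{\deg(u,G_t),h^{\mathrm{in}}(u)\}+\min\{\deg(u,G_1),h^{\mathrm{out}}(u)\}.$$
Sum over $u\in C\cap V_t$. Bound the first terms by Property~\ref{prop:main} for $\varphi_{t-1}$, $Q_1$ and $\beta_{t-1}$, and the second terms by~(\ref{eq:outside}). This gives
$$M_t\le K\beta_{t-1}^{1/3}(m+R_t)+Kr^{-2}|Q_1|\log^2s+O(m/\log s+s\log^3s),$$
where the last term is absent in the adaptive model. Lemma~\ref{lem:potential} completes the proof.
\end{proof}

\section{Structural Property --- Proof}\label{sec:structural}

\begin{theorem}[Main Structural Theorem]\label{thm:structural}
There is an absolute constant $K$ for which the following holds. Let $s\ge2$, $s/2\le|C|\le s$, $r\in(0,1)$ and $s^{-10}\le\beta\le\kappa^{-10}$. Fix a graph $G$ on $C$, a graph $H$ on $V$ and an embedding $\psi$. If $\pi$ is $\kappa$-spread on $C$, then Property~\ref{prop:main} holds with probability at least $1-s^{-4}$.
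\end{theorem}

Let $\gamma=\beta^{2/5}$. A \emph{scale} is a power of two $j$ with $1\le j\le s$. For each scale, let
$$I_j=\{x\in C:\ j\le\deg(x,H)\le j/\gamma\},\qquad b_j=\sum_{x\in I_j}\deg(x,H),$$
and let $\Gamma_j$ be the set of $H$-neighbors of vertices in $I_j$. These objects do not depend on $\pi$. We have $|\Gamma_j|\le s^2/\gamma\le s^6$. Each vertex lies in at most $1+\log(1/\gamma)$ of the sets $I_j$, so
\begin{equation}\label{eq:bj}
\sum_jb_j\le2m\,(1+\log(1/\gamma)).
\end{equation}

We first prove an inequality about discrete labelings, which is the only step that uses the randomness of $\pi$. We then apply it to labelings obtained from an embedding.

\subsection{An Exponential Moment Bound}

We discretize vectors by random hyperplanes~\cite{Charikar}. Let $\sigma(z)\in\Sigma=\{\pm1\}^\ell$ record on which side of $\ell$ independent uniformly random hyperplanes through the origin the vector $z$ lies. Let $\Delta$ be the Hamming metric on $\Sigma$, scaled so that $\Exp\,\Delta(\sigma(z),\sigma(z'))$ is the angle between $z$ and $z'$. By Hoeffding's inequality, we can choose $\ell=O(r^{-2}\log s)$ so that for any $3s^6$ unit vectors, with probability at least $1/2$, all pairwise angles are preserved up to an additive error $r$.

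Fix a scale $j$. A \emph{labeling} is a pair $f=(f_G,f_H)$ of maps $f_G:C\to\Sigma\cup\{\bot\}$ and $f_H:\Gamma_j\to\Sigma\cup\{\bot\}$. We say that $p\in C$ \emph{matches} $q\in\Gamma_j$ if neither $f_G(p)$ nor $f_H(q)$ is $\bot$ and $\Delta(f_G(p),f_H(q))\le4r$. For $x\in I_j$, let
$$A_x(f)=\{v\in C:\text{ some $G$-neighbor of $v$ matches some $H$-neighbor of $x$}\}.$$
One can think of $A_x(f)$ as a list of guesses for $\pi(x)$. Define
$$\hits(f,\pi)=|\{x\in I_j:\pi(x)\in A_x(f)\}|,\qquad\mu(f)=\frac{\kappa}{|C|}\sum_{x\in I_j}|A_x(f)|.$$
For a fixed $f$, the spread condition gives
\begin{equation}\label{eq:moment}
\Exp_\pi\,2^{\hits(f,\pi)}=\sum_{J\subset I_j}\Pr\big(\pi(x)\in A_x(f)\text{ for all }x\in J\big)\le\prod_{x\in I_j}\Big(1+\frac{\kappa|A_x(f)|}{|C|}\Big)\le2^{2\mu(f)}.
\end{equation}

Let $S_G\subset C$ and $S_H\subset\Gamma_j$ be random sets that contain each element with probability $1/j$. All these choices are independent of each other, of $\sigma$ and of $\pi$. Write $\omega=(\sigma,S_G,S_H)$. The \emph{default labeling} for $\omega$ has $f_H(q)=\sigma(\psi(q))$ for $q\in S_H$, and has the value $\bot$ in all other positions of $f_G$ and $f_H$. Let $\diff_\omega(f)$ be the number of positions in which $f$ differs from the default. Let $\Lambda=\log(2s^6|\Sigma|)=O(r^{-2}\log s)$.

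\begin{lemma}\label{lem:occam}
With probability at least $1-s^{-4}$ over $\pi$, the following holds for every scale $j$ and every choice of a labeling $f_\omega$ for each $\omega$ (the choice may depend on $\pi$):
\begin{equation}\label{eq:occam}
\Exp_\omega\hits(f_\omega,\pi)\le2\,\Exp_\omega\,\mu(f_\omega)+\Lambda\,\Exp_\omega\diff_\omega(f_\omega)+8\log s.
\end{equation}
\end{lemma}

\begin{proof}
Let
$$Z_j(\pi)=\Exp_\omega\sum_f2^{\hits(f,\pi)-2\mu(f)-\Lambda\diff_\omega(f)}.$$
There are at most $2s^6$ positions, each with $|\Sigma|$ non-default values. So for every $\omega$,
$$\sum_f2^{-\Lambda\diff_\omega(f)}\le\big(1+|\Sigma|2^{-\Lambda}\big)^{2s^6}\le e.$$
With~(\ref{eq:moment}), this gives $\Exp_\pi Z_j\le e$. By Markov's inequality, $Z_j(\pi)\le s^8$ for all scales, except with probability $e(1+\log s)s^{-8}\le s^{-4}$. For such $\pi$, keep only the term $f=f_\omega$ in the sum, take logarithms, and apply Jensen's inequality.
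\end{proof}

\subsection{Proof of the Main Structural Theorem}

Fix $\pi$ that satisfies Lemma~\ref{lem:occam}, and fix $\varphi$ and $Q$ as in Property~\ref{prop:main}. From now on, only $\omega$ is random. Write $R=\lng(\varphi)$ and $\val(u)=\min\{g(u),h(u)\}$; note that $\val(u)<s$. Let $U_j$ be the set of $\beta$-light vertices $u\in C$ such that
$$j\le\val(u)<2j\qquad\text{and}\qquad j\ge\gamma\max\{\deg(\pi^{-1}u,H),\,R/|C|\}.$$
If $u\in U_j$, then $\pi^{-1}u\in I_j$. A light vertex that lies in no $U_j$ has $\val(u)\le2\gamma(\deg(\pi^{-1}u,H)+R/|C|)$. The total value of these vertices is at most
\begin{equation}\label{eq:leftover}
2\gamma(2m+R).
\end{equation}

For $p\in C$, let $R(p)$ be the number of long edges of $G$ at $p$, so that $\sum_pR(p)=2R$. Call $u\in U_j$ \emph{congested} if
$$\sum_{p\in C:\ \angle(p,u)\le10r}R(p)>\sqrt\beta\,j\,|C|.$$
Let $U_j'$ be the set of vertices of $U_j$ that are not congested.

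\begin{claim}\label{cl:congested}
The congested vertices of all scales have total value $O(\sqrt\beta\log(1/\beta)\,R)$.
\end{claim}

\begin{proof}
Take a maximal set of congested vertices of $U_j$ with pairwise angles greater than $20r$. The angular balls of radius $10r$ around them are disjoint, so the set has at most $2R/(\sqrt\beta\,j|C|)$ members. Every congested vertex of $U_j$ is within angle $20r$ of a member, and the members are $\beta$-light. So $U_j$ has at most $2\sqrt\beta R/j$ congested vertices, of total value at most $4\sqrt\beta R$. Such vertices exist only if $\gamma R/|C|\le j<2R/(\sqrt\beta\,|C|)$, which leaves $O(\log(1/\beta))$ scales.
\end{proof}

\begin{claim}\label{cl:main}
For every scale, $\ j\,|U_j'|\le24\gamma b_j+12\Lambda|Q|+48j\log s$.
\end{claim}

\begin{proof}
Let $P$ be the set of vertices joined to $U_j'$ by a short edge of $G$. Call $\sigma$ \emph{accurate} if it preserves, up to $r$, all angles among the vectors $\varphi(p)$ for $p\in C$, and $\varphi(\pi q)$ and $\psi(q)$ for $q\in\Gamma_j$. This happens with probability at least $1/2$. If $\sigma$ is not accurate, let $f_\omega$ be the default labeling, for which $\hits$, $\mu$ and $\diff_\omega$ are zero. If it is accurate, change the default by setting
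$$f_G(p)=\sigma(\varphi(p))\ \text{ for }p\in S_G\cap P,\qquad f_H(q)=\sigma(\varphi(\pi q))\ \text{ for }q\in S_H\cap Q.$$
We estimate the three expectations in~(\ref{eq:occam}).

\smallskip\noindent\emph{Changed positions.} Since $P\subset C\subset Q$, we have $\Exp\diff_\omega(f_\omega)\le2|Q|/j$.

\smallskip\noindent\emph{Hits.} Let $u\in U_j'$ and $x=\pi^{-1}u$. At least $j$ vertices $p$ are joined to $u$ by short edges of $G$, and all of them lie in $P$. For at least $j$ $H$-neighbors $q$ of $x$, the vertex $\pi q$ is covered and within angle $r$ of $u$. With probability at least $\frac12(1-1/e)^2\ge\frac16$, the map $\sigma$ is accurate, one such $p$ lies in $S_G$, and one such $q$ lies in $S_H$.

Suppose that this happens. If $q\in Q$, then $f_H(q)=\sigma(\varphi(\pi q))$. If $q\notin Q$, then $\pi q=q$ and $f_H(q)=\sigma(\psi(q))$, and $\psi(q)$ is within angle $r$ of $\varphi(q)$ because $q$ is covered. In both cases, $f_G(p)$ and $f_H(q)$ encode vectors at angle at most $3r$. So $p$ matches $q$, and $\pi(x)=u\in A_x(f_\omega)$. Therefore $\Exp\hits(f_\omega,\pi)\ge|U_j'|/6$.

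\smallskip\noindent\emph{Sizes of the lists.} For $q\in\Gamma_j$, let $B_q$ be the set of vertices that have a $G$-neighbor matching $q$. It is empty unless $\sigma$ is accurate and $q\in S_H$. Condition on such $\sigma$ and $S_H$. This determines $f_H(q)$ and the set
$$P_q=\{p\in P:\ \Delta(\sigma(\varphi(p)),f_H(q))\le4r\}.$$
The vertices that match $q$ are exactly those of $P_q\cap S_G$. Any two vertices of $P_q$ have codes within $8r$ of each other, so they are at angle at most $9r$. If $P_q$ is not empty, it therefore lies within angle $10r$ of some $u\in U_j'$.

A vertex joined to $P_q$ by a short edge of $G$ is within angle $11r$ of $u$. Since $u$ is light, there are at most $\beta|C|$ such vertices. Since $u$ is not congested, the expected number of long edges of $G$ at $P_q\cap S_G$ is at most $\frac1j\sum_{p\in P_q}R(p)\le\sqrt\beta\,|C|$. So the conditional expectation of $|B_q|$ is at most $2\sqrt\beta\,|C|$. As $\Pr(q\in S_H)=1/j$, we get $\Exp|B_q|\le2\sqrt\beta\,|C|/j$.

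The list $A_x(f_\omega)$ is the union of the sets $B_q$ over the $H$-neighbors $q$ of $x$. Using $\kappa\le\beta^{-1/10}$, we conclude that
$$\Exp\,\mu(f_\omega)\le2\kappa\sqrt\beta\;b_j/j\le2\gamma b_j/j.$$

Substituting the three estimates in~(\ref{eq:occam}) and multiplying by $6j$ proves the claim.
\end{proof}

The vertices of $U_j'$ have total value at most $2j|U_j'|$. Sum Claim~\ref{cl:main} over the at most $1+\log s$ scales, and use~(\ref{eq:bj}) and $\sum_jj\le2s\le4|Q|$. The result is
$$O\big(\gamma\log(1/\beta)\,m+r^{-2}|Q|\log^2s\big).$$
Now add~(\ref{eq:leftover}) and the bound of Claim~\ref{cl:congested}. Since $\sqrt\beta\le\gamma$ and $\gamma\log(1/\beta)=O(\beta^{1/3})$, we obtain Property~\ref{prop:main}. This proves Theorem~\ref{thm:structural}. \qed

\section{Applications}\label{sec:applications}

For a good $\pi$, Markov's inequality shows that a run of the algorithm meets twice its expected bound with probability at least $1/2$. In each application we make $O(\log n)$ independent runs and keep the best output, so that some run succeeds with probability at least $1-n^{-2}$.

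\subsection{Small Set Expansion}

The pieces themselves may have large boundaries, because we control only the edges that touch $C$. As in~\cite{MMV12}, a post-processing step is needed.

\begin{lemma}\label{lem:extract}
Suppose that we are given a partition of $V$, the size $|C|$, and a number $z\ge1$ that is at least $|\partial C|$ plus the number of cut edges inside $C$. In polynomial time, we can find a set $S$ with $|S|\ge|C|/2$ and $|\partial S|\le4z|S|/|C|$, such that $S$ lies in one piece or $|S|\le|C|$.
\end{lemma}

\begin{proof}
Let $\lambda=4z/|C|$. For each piece $P$, find a set $S_P\subset P$ that maximizes $\lambda|S_P|-|\partial S_P|$; this is a minimum cut computation. Comparison with the empty set gives $|\partial S_P|\le\lambda|S_P|$. Comparison with $P\cap C$ gives
$$\sum_P\lambda|S_P|\ge\sum_P\big(\lambda|P\cap C|-|\partial(P\cap C)|\big)\ge\lambda|C|-2z=\lambda|C|/2.$$
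If some $S_P$ has size at least $|C|/2$, return it. Otherwise, take the union of the sets $S_P$, one at a time, until its size first reaches $|C|/2$.
\end{proof}

We need not know $z$, since we can try every integer up to $n^2$ and keep the cheapest set of an admissible size.

\begin{proof}[Proof of Corollary~\ref{cor:sse}]
Run the algorithm with $D=\varnothing$. A successful run cuts $O(B)$ edges that touch $C$, and $|\partial C|\le m\le B$. Part I follows from Lemma~\ref{lem:extract}.

For part II, list the pieces of all runs. Suppose that no piece of a successful run contains $(1-\eps)s$ vertices of $C$. Since $\eps\le1/3$, some union of the sets $P\cap C$ then has size between $\eps s$ and $(1-\eps)s$. So at least $K_\eps\eps B$ edges of $G$ are cut, which is impossible if $K_\eps$ is large. Thus some piece $P$ has $|C\setminus P|\le\eps s$, and consequently $|P\setminus C|\le2\eps s$.
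\end{proof}

\subsection{Many Clusters and Unique Games}

In Uniform Metric Labeling, we are given a multigraph, a set of labels, and a nonnegative cost for assigning each label to each vertex. The goal is to minimize the total assignment cost plus the number of edges whose endpoints get different labels. Kleinberg and Tardos~\cite{KT} gave a polynomial-time $2$-approximation. An assignment can be prohibited by giving it a very large cost.

\begin{proof}[Proof of Theorem~\ref{thm:many}]
We may assume $s\le n$. Run the algorithm once for each size parameter $s,s/2,s/4,\dots$ that is at least $1$. For each $i$, choose among them a parameter $s_i$ with $s_i/2\le|C_i|\le s_i$. Let $m_i$ be the number of edges of $H$ that touch $C_i$.

Condition on the permutations of all clusters other than $C_i$. Then $F$ is an instance of Definition~\ref{def:model}. Its inner graph is $G[C_i]$, and its host graph is the partly permuted $H$ together with the rest of $G$. So, except with probability $s_i^{-2}$, the run with parameter $s_i$ cuts in expectation $O(m_i\log\kappa+s_i\log^6s_i)$ edges touching $C_i$. In the exceptional case, it cuts at most $m_i+s_i^2$ of them. The sum of $s_i^2$ over exceptional clusters has expectation at most $k\le n$, so it is at most $n\log n$ with probability $1-o(1)$.

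Now solve Uniform Metric Labeling on $F$. The labels are the pieces of all the runs, and a vertex may take, at zero cost, any piece that contains it. Every label class is a subset of a piece, so any labeling gives a valid partition. Consider the labeling that gives each vertex of $C_i$ its piece in the run with parameter $s_i$. It separates at most $|E_H|$ edges between clusters. Inside $C_i$, it separates only edges cut by that run. Since $\sum_im_i\le2|E_H|$ and $\sum_is_i\le2n$, its expected cost is $O(|E_H|\log\kappa+n\log^6n)$. The labeling we find costs at most twice as much.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ug}]
Let $F$ be the label-extended graph on $V\times[q]$, in which $(u,i)$ and $(v,i')$ are adjacent if some constraint on $(u,v)$ is satisfied by $(i,i')$. Forbid all pairs $(v,i),(v,i')$ with $i\ne i'$, and let $s=n$.

For the analysis, rename the values of each variable so that the all-ones assignment satisfies the original game. Let $C=V\times\{1\}$, with a copy of $G$ as its inner graph. Let the host graph contain all edges $((x,i),(y,i'))$ with $(x,y)\in H$, and let $\pi$ act on the first coordinate. This is an instance of the adaptive model with $m\le2q|E_H|$. By Theorem~\ref{thm:adaptive}, a successful run cuts $z=O(q|E_H|\log\kappa+qn\log^3n)$ edges that touch $C$.

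Every piece is a partial assignment. Solve Uniform Metric Labeling on the constraint multigraph, with pieces as labels. A variable $v$ may take any piece $P$ that assigns it a value. The cost is the number of constraints at $v$ that $P$ violates or does not fully assign. A labeling of cost $c$ gives an assignment that violates at most $c$ constraints. If each $v$ takes the piece containing $(v,1)$, then a constraint of $G$ whose copy in $C$ is uncut costs nothing, and any other constraint costs at most $3$. So the optimal labeling costs at most $3(z+|E_H|)$.
\end{proof}

\subsection{Balanced Cut}

We use the structure theorem of Arora, Rao and Vazirani~\cite[Theorem 1]{ARV} in the following form.

\begin{theorem}[\cite{ARV}]\label{thm:arv}
There is a constant $c_0>0$ with the following property. Consider $k$ unit vectors, not necessarily distinct, on which $d(x,y)=1-\langle x,y\rangle$ satisfies the triangle inequality and has average at least $1/3$ over all ordered pairs. Then a randomized polynomial-time algorithm finds two sets of at least $c_0k$ vectors each, at distance at least $c_0/\sqrt{\log k}$ from each other.
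\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}, in the adaptive model]
Run the algorithm with $s=n/2$, $D=\varnothing$ and $T_0=0$, and with two changes. First, iteration $t$ uses
$$\rho_t=c_1/\sqrt{\log(1/\beta_t)}\qquad\text{and}\qquad r_t=\sqrt{\rho_t/200}$$
in place of $\rho$ and $r$, where $c_1\le1/100$ is a small constant. Second, Step 4 is replaced as follows. Let $U$ be the set of active vertices within distance $3\rho_t$ of $N$.

\smallskip\noindent\emph{Case 1: $|U|\le0.9n$.} Pick $\tau\in[2\rho_t,3\rho_t]$ uniformly, and remove all vertices within distance $\tau$ of $N$ as a single piece. This piece lies in $U$ and contains all heavy vertices.

\smallskip\noindent\emph{Case 2: $|U|>0.9n$.} The balls of radius $\rho_t$ around the centers are disjoint, so $|N|\le4/\beta_t$. Assign each vertex of $U$ to a nearest center, and let $U_c$ be the set assigned to $c$. Take $\lfloor100|N||U_c|/|U|\rfloor$ copies of the vector $\varphi_t(c)$ for each $c\in N$. The total number $k$ of copies is between $99|N|$ and $100|N|$. So the copies of $c$ form at most a $\frac{100}{99}|U_c|/|U|$ fraction of all copies.

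By~(\ref{sdp:spread}), the average inner product over $U\times U$ is at most $s/|U|\le5/9$. Replacing two vertices by their centers increases their inner product by at most $6\rho_t$. Inner products are nonnegative, so their average over the copies is at most $(100/99)^2(5/9+6\rho_t)<2/3$, and Theorem~\ref{thm:arv} applies. Let $A_1$ and $A_2$ be the unions of the sets $U_c$ over the centers that appear in its two output sets. Then
$$|A_1|,|A_2|\ge0.99\,c_0|U|\ge c_0n/2,\qquad d_t(A_1,A_2)\ge\frac{c_0}{\sqrt{\log(400/\beta_t)}}-6\rho_t\ge\rho_t,$$
if $c_1$ is small enough. Pick $\tau\in[0,\rho_t)$ uniformly. Split the active vertices into two pieces, those within distance $\tau$ of $A_1$ and the rest, and stop.

\smallskip
In both cases the pieces have size at most $(1-\Omega(1))n$. An edge $e$ is cut in iteration $t$ with probability $O(d_t(e)/\rho_t)=O(\sqrt{L_t})\,d_t(e)$, where $L_t=\log(1/\beta_t)$.

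Now call $\pi$ good if Property~\ref{prop:main} holds for every pair $(r_t,\beta_t)$. This has probability $1-o(1)$. In the adaptive model, the proof of Theorem~\ref{thm:cost} uses only two facts about an iteration: it cuts all long edges, and it removes all heavy vertices. So the theorem still holds, with $a=O(\max_tr_t^{-2}\,n\log^2n)=O(n\log^{5/2}n)$. Recurrence~(\ref{eq:recurrence}) holds with $\sqrt{L_t}$ in place of $L_t$, and $\sum_t\sqrt{L_t}=O(\sqrt{\log n})$. Hence the expected number of cut edges that touch $C$ is
$$O\big((m+1)\sqrt{\log\kappa}+a\sqrt{\log n}\big)=O\big(m\sqrt{\log\kappa}+n\log^3n\big).$$
Lemma~\ref{lem:extract} gives a set $S$ with $n/4\le|S|\le(1-\Omega(1))n$ whose boundary has this order of size. This also completes the proof of Theorem~\ref{thm:adaptive}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:entropy}}\label{app:entropy}

\begin{proof}
I. The eigenvalues of $X$ lie in $[0,k]$ and sum to $k$. On this interval, $x-1\le x\ln x\le x\ln k$.

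II. Let $Z=(X+Y)/2$. The ranges of $X$ and $Y$ lie in the range of $Z$, so we may restrict to that subspace and assume that $Z$ is invertible. Let $(x_i,u_i)$ and $(z_j,v_j)$ be the eigenvalues and orthonormal eigenvectors of $X$ and $Z$. The inequality $\ln y\le y-1$ at $y=\sqrt{z/x}$ gives $x\ln(x/z)-x+z\ge(\sqrt x-\sqrt z)^2$, and this also holds for $x=0$. Since $\Tr X=\Tr Z$,
\begin{align*}
\Tr X(\ln X-\ln Z)&=\sum_{i,j}\langle u_i,v_j\rangle^2\big(x_i\ln(x_i/z_j)-x_i+z_j\big)\\
&\ge\sum_{i,j}\langle u_i,v_j\rangle^2\big(\sqrt{x_i}-\sqrt{z_j}\big)^2=\|\sqrt X-\sqrt Z\|_{\mathrm F}^2.
\end{align*}
Adding the same inequality for $Y$, we get
$$\Ent(X)+\Ent(Y)-2\Ent(Z)\ge\|\sqrt X-\sqrt Z\|_{\mathrm F}^2+\|\sqrt Y-\sqrt Z\|_{\mathrm F}^2\ge\tfrac12\|\sqrt X-\sqrt Y\|_{\mathrm F}^2.$$

III. Let $X'$ be obtained from $X$ by negating the two off-diagonal blocks. It is orthogonally similar to $X$, so $\Ent(X')=\Ent(X)$. The matrix $(X+X')/2$ is block-diagonal with blocks $X_1$ and $X_2$. Now apply part II.
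\end{proof}

\end{document}
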